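\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\type}{type}

\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\bx}{\mathbf{x}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}

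\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{question}[theorem]{Question}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\title[Non-existence of modules of small multiplicity]{Non-existence of
Cohen-Macaulay modules of small multiplicity and the range of Ulrich's
Gorenstein criterion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{13C14, 13H15, 13H10, 13A35}
\keywords{Cohen-Macaulay modules; Hilbert-Samuel multiplicity; Ulrich modules;
Minimal multiplicity; Complete intersections}

\begin{document}

\begin{abstract}
Ulrich's criterion for the Gorenstein property requires a maximal
Cohen-Macaulay module whose multiplicity is less than twice its number of
generators. We show that in each dimension $d\ge3$ there are Cohen-Macaulay
rings with no such module. More precisely, for every $\varepsilon>0$ we
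construct a $d$-dimensional Gorenstein local domain over which each
Cohen-Macaulay module of dimension $r$ has multiplicity at least
$r!-\varepsilon$ times its number of generators. In positive characteristic, the
ring can be taken to be a complete intersection with an isolated singularity,
and the constant $r!$ is optimal. As applications, these rings have no module of
minimal multiplicity of dimension at least three, and no weakly lim Ulrich
sequence.
\end{abstract}

\maketitle

\section{Introduction}

In what follows, $(R,\fm,k)$ is a commutative Noetherian local ring, and its
modules are finitely generated. We shorten Cohen-Macaulay to CM and maximal
Cohen-Macaulay to MCM. The multiplicity and the minimal number of generators of
a module $M$ are written $e(M)$ and $\mu(M)$.

A CM module satisfies $\mu(M)\le e(M)$, and it behaves much like the residue
field when these numbers are close. Ulrich \cite[Thm.~3.1]{Ul} proved that a CM
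ring $R$ is Gorenstein if it has an MCM module $M$ of positive rank with
$e(M)<2\mu(M)$ and $\Ext^i_R(M,R)=0$ for $1\le i\le\dim(R)$. Variants appear in
\cite{HH,JL,LM}. Dey, Ghosh and Saha \cite{DGS} showed that a CM module of any
dimension with $e(M)<2\mu(M)$ detects finite projective dimension through
finitely many Tor modules. They have parallel results for modules with
$e(M)<2\type(M)$ and for modules of minimal multiplicity. All these results take
the module as given. The reach of Ulrich's criterion thus depends on the
following existence problem.

\begin{question}\label{ques:main}
Does every CM local ring admit an MCM module $M$ such that $e(M)<2\mu(M)$?
\end{question}

Ulrich \cite{Ul} asked for more, namely an MCM module with $e(M)=\mu(M)$. These
\emph{Ulrich modules} exist over strict complete intersections \cite{HUB}, but
not in general. Yhee \cite{Yh} found non-CM domains without Ulrich modules, and
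Iyengar, Ma and Walker \cite{IMW} found two-dimensional CM rings without them,
including complete intersections. The survey \cite{An} describes recent examples
of projective varieties without Ulrich sheaves, and of a normal domain with no
MCM module at all \cite{OA}. These results either exclude the equality
$e(M)=\mu(M)$ or concern rings that are not CM. To our knowledge,
Question~\ref{ques:main} has remained open. Our main result answers it in the
negative in every dimension at least three.

\begin{maintheorem}[See Theorem~\ref{thm:main}]\label{thm-A}
Let $k$ be an infinite field, $d\ge2$ and $0<\varepsilon<1$. There is a complete
Gorenstein local domain $R$ of dimension $d$, with coefficient field $k$, such
that every nonzero CM $R$-module $M$ satisfies
\[
 e(M)\ge(r!-\varepsilon)\,\mu(M),\qquad\text{where } r=\dim(M).
\]
If $k$ has positive characteristic, then $R$ can be chosen to be a complete
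intersection with an isolated singularity, hence normal.
\end{maintheorem}

In particular, replacing $2$ by a larger constant does not repair
Question~\ref{ques:main}. The same rings lack the other modules mentioned above,
as well as the asymptotic substitutes for Ulrich modules introduced by Ma
\cite{Ma}.

\begin{maintheorem}[See Corollaries~\ref{cor:min-mult} and \ref{cor:lim}]
\label{thm-B}
The ring in Theorem~\ref{thm-A} can be chosen with the following further
properties.
\begin{enumerate}[\rm (1)]
\item Every CM module $M$ of dimension at least $3$ satisfies $e(M)>5\type(M)$,
and no such module has minimal multiplicity.
\item There is no weakly lim Ulrich sequence of $R$-modules.
\end{enumerate}
\end{maintheorem}

An inequality of Hanes \cite{Han} shows that Theorem~\ref{thm-A} is sharp in
positive characteristic; see Proposition~\ref{prop:Hanes}. This determines the
dimensions in which Question~\ref{ques:main} has a positive answer there.

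\begin{maintheorem}[See Theorem~\ref{thm:dichotomy}]\label{thm-C}
Fix a prime $p$ and an integer $d\ge0$. Every $F$-finite CM local ring of
characteristic $p$ and dimension $d$ has an MCM module with $e(M)<2\mu(M)$ if
and only if $d\le2$.
\end{maintheorem}

Our method loosely resembles that of \cite[Prop.~3.2 and Thm.~3.7]{DGS}.
There, $M$ is cut down by a minimal reduction, so that
multiplicity becomes length. Comparing this length with the number of generators
yields a decreasing sequence of non-negative integers, which gives the
conclusion after boundedly many steps. Here we cut $M$ down by powers of a
minimal reduction to get a module $V$, and compare its length with its number of
generators over the parameter subring. The decreasing sequence consists of the
lengths of $z^{2^i}V$ for an element $z\in\fm$. After boundedly many steps it
lets us kill a power of $z$ while almost preserving that comparison
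(Lemma~\ref{lem:descent}). The outcome is an upper bound for $\mu(M)$ in which
high powers of elements of $\fm$ may be treated as zero.

We apply this to CM rings in which the defining relations of the non-CM ring
$T=k+(s_1,\dots,s_d)^N$ hold modulo high powers. An MCM $T$-module is a module
over $k[s_1,\dots,s_d]$, and so has few generators over $T$. This obstruction is
the one used by Yhee \cite{Yh}. The new point is that a quantitative form of it
can be transferred to CM rings.

The article is arranged as follows. Section~\ref{sec:prelim} fixes notation and
collects facts on multiplicities. Section~\ref{sec:bounds} proves the bounds on
numbers of generators, first for modules of finite length and then in general.
Section~\ref{sec:rings} constructs the rings and proves Theorem~\ref{thm-A}.
Theorems~\ref{thm-B} and \ref{thm-C} are derived in Section~\ref{sec:appl}.

\section{Preliminaries}\label{sec:prelim}

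We write $\lambda(-)$ for length. For a finite-dimensional module over a
$k$-algebra, it means the dimension over $k$. The multiplicity of a module is
always normalized by the dimension of that module. For a sequence
$\bx=x_1,\dots,x_r$, we put $\bx^{[t]}=x_1^t,\dots,x_r^t$, and we use the same
symbols for the ideals that these sequences generate.

\begin{remark}\label{rmk:mult}
Let $\bx$ be a system of parameters of a nonzero module $M$ of dimension $r$, and
set $\chi_1(\bx;M):=\lambda(M/\bx M)-e(\bx;M)$. The following facts are standard;
see \cite[\S\S4.6--4.7]{BH}.
\begin{enumerate}[\rm (1)]
\item $\chi_1(\bx;M)\ge0$, with equality if $M$ is CM.
\item $e(\bx^{[t]};M)=t^re(\bx;M)$.
\item If $\bx$ is a \emph{reduction of $\fm$ with respect to $M$}, that is,
$\fm^{n+1}M=\bx\fm^nM$ for some $n$, then $e(\bx;M)=e(M)$.
\end{enumerate}
\end{remark}

\begin{definition}\label{defn:defect}
Let $\bx=x_1,\dots,x_r$, and let $V$ be a module with $\lambda(V/\bx V)<\infty$.
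For $t\ge1$, set
\[
 \delta_t(\bx;V):=t^r\lambda(V/\bx V)-\lambda(V/\bx^{[t]}V).
\]
\end{definition}

This number is non-negative, because $V/\bx^{[t]}V$ is filtered by $t^r$
quotients of $V/\bx V$. It is additive on direct sums. In the setting of
Remark~\ref{rmk:mult}, parts (1) and (2) give
$\lambda(M/\bx^{[t]}M)\ge t^re(\bx;M)$, and hence
\begin{equation}\label{eq:delta-chi}
 \delta_t(\bx;M)\le t^r\chi_1(\bx;M).
\end{equation}
The next lemma says that a module with small $\delta_4$ behaves almost like a
free module over the truncated parameter ring.

\begin{lemma}\label{lem:almost-free}
Let $B=k[x_1,\dots,x_r]/\bx^{[4]}$, where the $x_i$ are indeterminates, and let
$V$ be a finitely generated $B$-module. Put $g=\lambda(V/\bx V)$ and
$\delta=\delta_4(\bx;V)$. For an ideal $J$ of $B$ and $x\in B$, the following
hold.
\begin{enumerate}[\rm (1)]
\item $\lambda(V/JV)\ge g\,\lambda(B/J)-\delta$.
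\item $\lambda\big((JV:_Vx)/(J:_Bx)V\big)\le\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
There is an exact sequence $0\to Z\to B^g\to V\to0$, and $\lambda(Z)=\delta$.
Tensoring it with $B/J$ gives (1). It also shows that $\Tor_1^B(V,B/(J,x))$
embeds in $Z/(J,x)Z$, so this Tor has length at most $\delta$. Now tensor the
exact sequence
\[
 0\to B/(J:_Bx)\xrightarrow{\ x\ }B/J\to B/(J,x)\to0
\]
with $V$. We see that the module in (2) is a quotient of that Tor.
\end{proof}

\begin{notation}\label{notation}
For the rest of the article, except in Proposition~\ref{prop:Hanes} and
Theorem~\ref{thm:dichotomy}, the field $k$ is infinite. Given $d\ge2$ and
$N\ge2$, set
\[
 S=k[s_1,\dots,s_d],\qquad \fn=(s_1,\dots,s_d),\qquad \fc=\fn^N,\qquad T=k+\fc.
\]
The ring $T$ does not depend on the choice of a basis of $S_1$. As $T$-modules,
$S$ is generated by the monomials of degree less than $N$, and $\fc$ by the
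monomials of degree at least $N$ and less than $2N$. For $2\le r\le d$, put
\[
 \rho_r=\rho_r(N):=\binom{N+r-1}{r}N^{-r}.
\]
Then $\rho_r\le1$, and $\rho_r(N)\to1/r!$ as $N\to\infty$.
\end{notation}

\section{Bounds on the number of generators}\label{sec:bounds}

We begin with three statements about modules of finite length. The first is an
approximate version of Fitting's lemma. What matters is that the bound on the
exponent $m$ does not depend on $V$.

\begin{lemma}\label{lem:descent}
Let $\bx=x_1,\dots,x_r$ and $z$ be elements of $R$, and let $V$ be an $R$-module
of finite length with $\bx^{[4]}V=0$. For each $j\ge1$, there is an integer $m$
with $1\le m\le2^j$ such that
\[
 \delta_4(\bx;V/z^mV)\le\delta_4(\bx;V)+4^r\lambda(V)/j.
\]
\end{lemma}

\begin{proof}
For $m\ge1$, set $\kappa_m=\lambda(z^mV)-\lambda(z^{2m}V)\ge0$, and consider
\[
 \varphi\colon V\longrightarrow U:=V/z^mV\oplus z^mV,\qquad
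 v\longmapsto(v+z^mV,\ z^mv).
\]
Its kernel is that of the surjection $z^m\colon z^mV\to z^{2m}V$, so it has
length $\kappa_m$. Since $\lambda(U)=\lambda(V)$, the cokernel of $\varphi$ has
length $\kappa_m$ too. Hence $\lambda(U/\bx U)\le\lambda(V/\bx V)+\kappa_m$, and
therefore
\[
 \delta_4(\bx;V/z^mV)\le\delta_4(\bx;U)\le\delta_4(\bx;V)+4^r\kappa_m.
\]
The sum $\sum_{i=0}^{j-1}\kappa_{2^i}$ telescopes and is at most $\lambda(V)$.
So one of its terms is at most $\lambda(V)/j$.
\end{proof}

The second is a form of Lech's lemma on independent elements \cite{Le} with an
error term.

\begin{lemma}\label{lem:Lech}
Let $W$ be a finite-dimensional $S$-module, and let $r\le d$. Put
$\bs=s_1,\dots,s_r$ and $\bx=\bs^{[N]}$. Then
\[
 \lambda(W/\bs W)\le N^{-r}\lambda(W/\bx W)+\delta_2(\bx;W).
\]
\end{lemma}

\begin{proof}
For positive integers $a_1,\dots,a_r$, put
\[
 f(a_1,\dots,a_r)=\lambda\big(W/(s_1^{a_1},\dots,s_r^{a_r})W\big)/(a_1\cdots a_r).
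\]
Fix all the arguments except $a_i$, write $f_a$ for the value at $a_i=a$, and let
$W'=W/(s_j^{a_j}:j\ne i)W$. Then $f_a$ is the mean of the first $a$ terms of the
non-increasing sequence
\[
 c_n=\lambda(s_i^nW'/s_i^{n+1}W')\Big/\prod_{j\ne i}a_j,\qquad n\ge0.
\]
Thus $f$ is non-increasing in each argument. Moreover, each of
$c_1,\dots,c_{N-1}$ is at least the mean of $c_N,\dots,c_{2N-1}$, which equals
$2f_{2N}-f_N$. Hence $Nf_N\ge f_1+(N-1)(2f_{2N}-f_N)$, that is,
\[
 f_1-f_{2N}\le(2N-1)(f_N-f_{2N}).
\]
Set $\phi=f(2N,\dots,2N)$. If all the fixed arguments are at most $2N$, then
$f_{2N}\ge\phi$, and it follows that $f_1-\phi\le(2N-1)(f_N-\phi)$. Lowering the
arguments from $N$ to $1$ one at a time, we get
\[
 f(1,\dots,1)-\phi\le(2N-1)^r\big(f(N,\dots,N)-\phi\big)
 =\Big(\frac{2N-1}{2N}\Big)^r\delta_2(\bx;W).
\]
The assertion follows because $\phi\le f(N,\dots,N)$.
\end{proof}

The third is the quantitative form of Yhee's obstruction.

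\begin{proposition}\label{prop:T}
There is a constant $C$, depending only on $d$ and $N$, with the following
property. Let $2\le r\le d$ and $\bx=s_1^N,\dots,s_r^N$, and let $V$ be a
finite-dimensional $T$-module with $\bx^{[4]}V=0$. Then
\[
 \lambda(V/\fc V)\le\rho_r\,\lambda(V/\bx V)+C\,\delta_4(\bx;V).
\]
\end{proposition}

\begin{proof}
Put $g=\lambda(V/\bx V)$ and $\delta=\delta_4(\bx;V)$. We compare $V$ with an
$S$-module. The finite-dimensional space $H=\Hom_T(\fc,V/\bx^{[3]}V)$ is an
$S$-module by the rule $(\sigma\varphi)(c)=\varphi(\sigma c)$, and this extends
its $T$-module structure. Define a $T$-linear map $\iota\colon V\to H$ by
$\iota(v)(c)=cv+\bx^{[3]}V$. Let $W$ be the $S$-submodule generated by
$\iota(V)$.

\emph{Step 1: the kernel of $\iota$.} We have
$\ker\iota\subseteq(\bx^{[3]}V:_Vx_1)$. In the ring $B$ of
Lemma~\ref{lem:almost-free}, the ideal $(\bx^{[3]}:x_1)$ lies in $\bx^{[2]}$. So
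part (2) of that lemma gives
\begin{equation}\label{eq:kernel}
 \lambda\big((\ker\iota+\bx^{[2]}V)/\bx^{[2]}V\big)\le\delta.
\end{equation}

\emph{Step 2: the cokernel of $\iota$.} Let $n_1$ and $n_2$ be the numbers of
monomial generators of $S$ and of $\fc$ listed in Notation~\ref{notation}. We
claim that
\begin{equation}\label{eq:cokernel}
 \kappa:=\lambda(W/\iota(V))\le n_1(1+n_2)\delta.
\end{equation}
Fix a monomial $\sigma$ of degree less than $N$. For $v\in V$, the identity
$x_2(\sigma x_1)v=x_1(\sigma x_2)v$ shows that $(\sigma x_1)v\in(x_1V:_Vx_2)$. In
$B$ we have $(x_1:x_2)=(x_1,x_2^3)$. By Lemma~\ref{lem:almost-free}.(2), there is
a subspace $V_1\subseteq V$ of codimension at most $\delta$, with $k$-linear maps
$v\mapsto v'$ and $v\mapsto v''$ from $V_1$ to $V$, such that
\[
 (\sigma x_1)v=x_1v'+x_2^3v''\qquad\text{for all }v\in V_1.
\]
Let $c$ be one of the $n_2$ generators of $\fc$. For $v\in V_1$,
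\[
 x_1\big((\sigma c)v-cv'\big)=c\big((\sigma x_1)v-x_1v'\big)=x_2^3\,cv''.
\]
Thus $(\sigma c)v-cv'\in(x_2^3V:_Vx_1)$. In $B$ we have
$(x_2^3:x_1)=(x_1^3,x_2^3)$. By the same lemma,
$(\sigma c)v-cv'\in\bx^{[3]}V$ for all $v$ in a subspace of codimension at most
$\delta$ in $V_1$. Intersect these subspaces over all $c$. We find that
$\sigma\iota(v)=\iota(v')$ for all $v$ in a subspace of codimension at most
$(1+n_2)\delta$ in $V$. Since $W=\sum_\sigma\sigma\iota(V)$, the claim follows.

\emph{Step 3: comparison of lengths.} Clearly $\lambda(W/\bx W)\le g+\kappa$. The
module $\bx^{[2]}W/\bx^{[2]}\iota(V)$ is a quotient of $(W/\iota(V))^r$. Hence
\eqref{eq:kernel} and Lemma~\ref{lem:almost-free}.(1) give
\[
 \lambda(W/\bx^{[2]}W)\ge\lambda\big(V/(\ker\iota+\bx^{[2]}V)\big)-r\kappa
 \ge2^rg-2\delta-r\kappa.
\]
Consequently, $\delta_2(\bx;W)\le(2^r+r)\kappa+2\delta$.

Since $\fc$ is an ideal of $S$, we have $\fc W=\iota(\fc V)$. As
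$\bx^{[2]}\subseteq\fc$, it follows from \eqref{eq:kernel} that the kernel of
$V/\fc V\to W/\fc W$ has length at most $\delta$. With $\bs=s_1,\dots,s_r$, the
module $W/(\bs)^NW$ is filtered by $\binom{N+r-1}{r}$ quotients of $W/\bs W$, and
it maps onto $W/\fc W$. Therefore Lemma~\ref{lem:Lech} yields
\begin{align*}
 \lambda(V/\fc V)&\le\delta+\binom{N+r-1}{r}\lambda(W/\bs W)\\
 &\le\delta+\binom{N+r-1}{r}\big(N^{-r}(g+\kappa)+(2^r+r)\kappa+2\delta\big).
\end{align*}
In view of \eqref{eq:cokernel}, this proves the proposition.
\end{proof}

We now single out the rings to which these estimates apply.

\begin{definition}\label{defn:model}
Let $b\ge1$ and $L\ge3$. A local $k$-algebra $(R,\fm)$ with residue field $k$ is
a \emph{$(b,L)$-model} of $T$ if there are $z_1,\dots,z_b\in\fm$ and a
$k$-algebra homomorphism
\[
 \psi\colon T\longrightarrow R/(z_1^L,\dots,z_b^L)
\]
such that $\psi(\fc)$ lies in the maximal ideal, and some lifts
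$x_1,\dots,x_d\in R$ of the elements $\psi(s_1^N),\dots,\psi(s_d^N)$ generate a
reduction of $\fm$.
\end{definition}

Such a ring has dimension at most $d$.

\begin{lemma}\label{lem:reduction}
Let $R$ be a $(b,L)$-model of $T$, and let $M$ be an $R$-module of dimension
$r\ge1$. There is a basis $l_1,\dots,l_d$ of $S_1$ such that any lifts of
$\psi(l_1^N),\dots,\psi(l_r^N)$ form a reduction of $\fm$ with respect to $M$.
When $r=d$, one may take $l_i=s_i$.
\end{lemma}

\begin{proof}
The Veronese ring $S^{(N)}=\bigoplus_nS_{nN}$ is generated by $S_N$ subject to
quadratic relations. Since $(z_1^L,\dots,z_b^L)\subseteq\fm^3$, the map $\psi$
induces a homomorphism $S^{(N)}\to\gr_\fm(R)$ of standard graded $k$-algebras. It
is finite by the reduction hypothesis. So $\gr_\fm(M)$ is a finitely generated
$S^{(N)}$-module of dimension $r$, and its support in
$\Proj S^{(N)}=\mathbb P^{d-1}_k$ has dimension $r-1$.

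As $k$ is infinite, there is a basis of $S_1$ whose first $r$ members have no
common zero on this support. Any basis will do if $r=d$. Then
$l_1^N,\dots,l_r^N$ is a homogeneous system of parameters of $\gr_\fm(M)$, and
Nakayama's lemma completes the proof.
\end{proof}

\begin{theorem}\label{thm:bound}
Given $d$, $N$, $b$ and a real number $\eta>0$, there exist $L\ge3$ and $C'$ with
the following property. Let $R$ be a $(b,L)$-model of $T$, let $M$ be an
$R$-module of dimension $r\ge2$, and let $\bx=x_1,\dots,x_r$ be a reduction as in
Lemma~\ref{lem:reduction}. Then
\[
 \mu(M)\le(\rho_r+\eta)\,e(M)+C'\chi_1(\bx;M).
\]
In particular, $\mu(M)\le(\rho_r+\eta)\,e(M)$ if $M$ is CM.
\end{theorem}

\begin{proof}
Let $C$ be as in Proposition~\ref{prop:T}. Choose $j\ge2$ with
$16^dCb/j\le\eta$, and set $L=2^j$. After a linear change of coordinates in $S$,
we may assume that $x_i$ lifts $\psi(s_i^N)$ for $1\le i\le r$. Put
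\[
 \chi=\chi_1(\bx;M),\qquad g=\lambda(M/\bx M)=e(M)+\chi,\qquad V=M/\bx^{[4]}M.
\]
Then $\lambda(V)\le4^rg$, and $\delta_4(\bx;V)\le4^r\chi$ by
\eqref{eq:delta-chi}.

Apply Lemma~\ref{lem:descent} successively to $z_1,\dots,z_b$. We obtain a
quotient $V'=V/(z_1^{m_1},\dots,z_b^{m_b})V$, with $1\le m_i\le L$, such that
\[
 \delta_4(\bx;V')\le4^r\chi+16^rbg/j.
\]
The module $V'$ is killed by $z_1^L,\dots,z_b^L$. So it is a $T$-module through
$\psi$, and $s_i^N$ acts on it as $x_i$ for $1\le i\le r$. Moreover,
$V'/\fm V'=M/\fm M$, $\fc V'\subseteq\fm V'$ and $\lambda(V'/\bx V')\le g$. Hence
Proposition~\ref{prop:T} gives
\[
 \mu(M)\le\lambda(V'/\fc V')\le\rho_rg+C(4^r\chi+16^rbg/j)
 \le(\rho_r+\eta)g+4^dC\chi.
\]
Thus $C'=4^dC+1+\eta$ has the required property.
\end{proof}

\section{Construction of Gorenstein and complete intersection rings}
\label{sec:rings}

In Theorem~\ref{thm:bound}, the integer $L$ depends on $b$. We therefore need CM
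models in which $b$ stays fixed while $L$ grows. We obtain them by adjoining
roots of the relations of $T$. The difficulty is to keep those roots integral
over $(x_1,\dots,x_d)$.

Let $s^\alpha$ run over the monomials with $N\le|\alpha|<2N$, other than
$s_1^N,\dots,s_d^N$. Fix a presentation
\begin{equation}\label{eq:presentation}
 T=k[X,Y]/(f_1,\dots,f_u),\qquad X_i\mapsto s_i^N,\quad Y_\alpha\mapsto s^\alpha.
\end{equation}
In positive characteristic, we use the Frobenius map to cut out $T$ up to
nilpotents by a regular sequence, as in \cite{Har}.

\begin{proposition}\label{prop:char-p}
Suppose that $k$ has characteristic $p>0$ and that $N$ is a power of $p$. There
is an integer $b$ such that, for every $L\ge3$, some complete $(b,L)$-model of
$T$ is a $d$-dimensional complete intersection with an isolated singularity.
\end{proposition}

\begin{proof}
Let $Q=k[[X,Y,Z_1,\dots,Z_u]]$, with maximal ideal $\fq$. Denote all its
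variables by $W_1,\dots,W_b$. Note that $b$ does not depend on $L$. Let
$F_1,\dots,F_c$, where $c=b-d$, be the polynomials
\[
 Y_\alpha^N-X^\alpha\quad(\text{for all }\alpha),\qquad
 Z_j^L-f_j\quad(1\le j\le u).
\]
Modulo the polynomials of the first kind, $f_j^N$ is congruent to a polynomial in
$X$ alone. That polynomial maps to zero in $T$, so it is zero. Hence each $Z_j$
is nilpotent in $Q/(F)$. Each $Y_\alpha$ is integral over $(X)$ in this ring,
because $|\alpha|\ge N$. So, for some $n$,
\begin{equation}\label{eq:red}
 \fq^{n+1}\subseteq(X)\fq^n+(F).
\end{equation}

Fix $h\ge\max\{n+2,\,bL\}$. Let $F_i'$ be obtained from $F_i$ by adding a
$k$-linear combination of the monomials of degrees $h$ and $h+1$. Put
$R=Q/(F_1',\dots,F_c')$. By Nakayama's lemma, \eqref{eq:red} also holds with $F'$
in place of $F$. Thus $(X)R$ is a reduction of the maximal ideal. In particular,
$\dim(R)\le d$, so $R$ is a complete intersection of dimension $d$. Since
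$\fq^h\subseteq(W_1^L,\dots,W_b^L)$, we have
\[
 R/(W_1^L,\dots,W_b^L)=Q/(F,W_1^L,\dots,W_b^L),
\]
and every $f_j$ is zero in this ring. By \eqref{eq:presentation}, $R$ is a
$(b,L)$-model of $T$.

It remains to choose the added coefficients. Let $\mathbb A$ be the affine space
that they range over, and let $P\in\overline k^{\,b}$ be a nonzero point. If
$W_i(P)\ne0$, then the monomials $W_i^h$ and $W_i^hW_j$ span the space of
first-order jets at $P$. So the affine-linear map from $\mathbb A$ that records
$F'(P)$ and the Jacobian matrix of $F'$ at $P$ is surjective. Therefore the
condition that $F'(P)=0$ and this matrix has rank less than $c$ has codimension
$c+(b-c+1)=b+1$ in $\mathbb A$. As $P$ varies in dimension $b$, the coefficients
for which this happens at some $P\ne0$ lie in a proper closed subset of
$\mathbb A$. Choose a $k$-point outside it. Then $F'$ and the maximal minors of
its Jacobian matrix generate an ideal containing a power of $\fq$. Hence $R$ is
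regular on its punctured spectrum.
\end{proof}

In characteristic zero, we replace the Frobenius map by the Euler derivation.
Taking the kernel of a derivation is suggested by the theory of ribbons
\cite{BE}. The last step below is the double cover studied in \cite{BDS}.

\begin{proposition}\label{prop:char-0}
Suppose that $k$ has characteristic zero. For every $L\ge3$, some complete
$(u+1,L)$-model of $T$ is a $d$-dimensional Gorenstein domain.
\end{proposition}

\begin{proof}
Choose distinct primes $L_1,\dots,L_u\ge L$, which are necessarily odd. Put
$h=N\max_jL_j$, $\widehat S=k[[s_1,\dots,s_d]]$ and
$\widehat T=k+\fn^N\widehat S$.

\emph{Step 1: a derivation.} Let $\partial\colon\widehat S\to\Omega=
\bigoplus_i\widehat S\,\partial s_i$ be the usual differential. Let
$\theta\colon\Omega\to\fn\widehat S$ be the $\widehat S$-linear surjection with
$\theta(\partial s_i)=s_i$. Put $\Omega'=\theta^{-1}(\fn^N\widehat S)$, and choose
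generators $\omega_1,\dots,\omega_t$ of $\Omega'$. The map $\theta\partial$
multiplies a form of degree $i$ by $i$, so it is bijective on $\fn/\fn^N$. Hence
\begin{equation}\label{eq:Euler}
 \partial\widehat S+\Omega'=\Omega\qquad\text{and}\qquad
 \partial^{-1}(\Omega')=\widehat T.
\end{equation}
Also $s_1^h\Omega\subseteq\Omega'$. Set
\[
 E=\widehat S[v_1,\dots,v_t]\big/\big(v_i^2-s_1^{2h}(s_2+is_1):1\le i\le t\big),
 \qquad I=(v_1,\dots,v_t)E.
\]
The ring $E$ is complete and local, and it is free over $\widehat S$ on the
squarefree monomials in the $v_i$. So it is CM. It is a domain, because the
$s_2+is_1$ are pairwise non-associate primes of $\widehat S$. For $\xi\in E$, let
$\xi_0$ and $\xi_i$ be the coefficients of $1$ and $v_i$ in this basis.

The module $\overline\Omega=\Omega/s_1^h\Omega$ is an $E$-module of depth $d-1$,
with $I$ acting as zero. The derivation $\widehat S[v]\to\overline\Omega$ that
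extends $\partial$ and sends $v_i$ to $\omega_i$ kills the defining equations of
$E$. It thus induces a derivation
\[
 D\colon E\longrightarrow\overline\Omega,\qquad
 D\xi=\partial\xi_0+\textstyle\sum_i\xi_i\omega_i.
\]
Let $R_0=\ker D$, a closed $k$-subalgebra of $E$. By \eqref{eq:Euler}, $D$ is
surjective and $\{\xi_0:\xi\in R_0\}=\widehat T$. Choose $x_i,y_\alpha\in R_0$
whose coefficients of $1$ are $s_i^N$ and $s^\alpha$, and put
$\varphi_j=f_j(x,y)$. Then $\varphi_j\in I$ by \eqref{eq:presentation}.

\emph{Step 2: the ring $R_0$.} Let $w$ be a discrete valuation of $\Frac(E)$
centered at the maximal ideal of $E$, and put $w_0=\min_iw(s_i)$. Every element
of $I$ has value at least $hw_0$, and $h>N$. Hence $\min_iw(x_i)=Nw_0$. The
following elements have value at least $Nw_0$: each $s_i^N$, and each element of
$R_0$ that is a nonunit of $E$. Moreover, $w(\varphi_j)\ge L_jNw_0$. By the
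valuative criterion \cite[Thm.~6.8.3]{SH}, the former elements are integral over
$\bx E$, where $\bx=x_1,\dots,x_d$, and $\varphi_j$ is integral over
$(\bx)^{L_j}E$.

In particular, $\bx$ is a system of parameters of $E$. So $E$ is finite over
$k[[\bx]]\subseteq R_0$. It follows that $R_0$ is a complete Noetherian local
domain of dimension $d$ with residue field $k$. Let $\fm_0$ be its maximal ideal.
Integral dependence on ideals descends along integral extensions
\cite[Prop.~1.6.1]{SH}. Hence $\bx R_0$ is a reduction of $\fm_0$, and
$\varphi_j$ is integral over $\fm_0^{L_j}$. Finally, $D$ is $R_0$-linear, and the
exact sequence
\[
 0\to R_0\to E\xrightarrow{\ D\ }\overline\Omega\to0
\]
gives $\depth(R_0)\ge d$. Thus $R_0$ is CM.

\emph{Step 3: adjoining roots.} Let $y$ be the element $y_\alpha$ for which
$s^\alpha=s_1s_2^{N-1}$. Define
\[
 R_1=R_0[z_1,\dots,z_u]\big/\big(z_j^{L_j}-\varphi_j-x_2^{L_j}y:1\le j\le u\big).
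\]
This ring is finite free over $R_0$, hence CM, and it is local with residue field
$k$. Each $z_j$ is integral over $\fm_0R_1$. So $\bx R_1$ is a reduction of the
maximal ideal $\fm_1$ of $R_1$. Also, $\varphi_j\in(z_j^L,x_2^L)$ for all $j$.
Therefore $R_1$ is a $(u+1,L)$-model of $T$, with respect to the elements
$z_1,\dots,z_u,x_2$.

To see that $R_1$ is a domain, extend the $s_1$-adic valuation of $\widehat S$ to
a valuation $\nu$ of $\Frac(E)$. The elements $s_2+is_1$ have value zero, so the
extension is unramified and $\nu$ is integer-valued. On $I$ we have
$\nu\ge h\ge2$. Hence $\nu(x_2)=0$, $\nu(y)=1$ and
$\nu(\varphi_j+x_2^{L_j}y)=1$. By Eisenstein's criterion, each defining
polynomial of $R_1$ is irreducible over $\Frac(R_0)$. Their degrees are pairwise
coprime, so $R_1\otimes_{R_0}\Frac(R_0)$ is a field. Its degree over $\Frac(R_0)$
is odd, and $\nu(y)=1$, so $y$ is not a square in it.

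\emph{Step 4: a Gorenstein double cover.} The canonical module of the complete CM
domain $R_1$ is isomorphic to an ideal $\fa\subseteq\fm_1$; see
\cite[3.3.18]{BH}. Let
\[
 R=R_1\oplus\fa\sqrt y\subseteq\Frac(R_1)(\sqrt y).
\]
This is a complete local domain with maximal ideal $\fm_1\oplus\fa\sqrt y$, and
it is MCM over $R_1$. The square of an element of $\fa\sqrt y$ lies in $\fm_1^2$.
Hence $\bx R$ is a reduction of the maximal ideal, and $R$ is again a
$(u+1,L)$-model. Since $\Hom_{R_1}(\fa,\fa)=R_1$, the $R$-module
$\Hom_{R_1}(R,\fa)$ is freely generated by the map $a'+a\sqrt y\mapsto a$. So $R$
is Gorenstein by \cite[3.3.7]{BH}.
\end{proof}

We can now prove Theorem~\ref{thm-A}, in a form that covers some non-CM modules
as well.

\begin{theorem}\label{thm:main}
Let $k$ be an infinite field, $d\ge2$ and $0<\varepsilon<1$. There exist a
complete Gorenstein local domain $R$ of dimension $d$ with coefficient field $k$,
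a system of parameters $\bx$ of $R$, and a constant $C'$, such that the following
hold.
\begin{enumerate}[\rm (1)]
\item Every nonzero CM $R$-module $M$ of dimension $r$ satisfies
$e(M)\ge(r!-\varepsilon)\mu(M)$.
\item Every $R$-module $M$ of dimension $d$ satisfies
$\mu(M)\le e(M)/(d!-\varepsilon)+C'\chi_1(\bx;M)$.
\item If $k$ has positive characteristic, then $R$ is a complete intersection
with an isolated singularity.
\end{enumerate}
\end{theorem}

\begin{proof}
Choose $N\ge2$ and $\eta>0$ such that $\rho_r(N)+\eta\le1/(r!-\varepsilon)$ for
$2\le r\le d$. In characteristic $p$, take $N$ to be a power of $p$. Let $b$ be
as in Proposition~\ref{prop:char-p} in positive characteristic, and let $b=u+1$
otherwise. Next take $L$ and $C'$ from Theorem~\ref{thm:bound}. Finally, let $R$
be the $(b,L)$-model given by Proposition~\ref{prop:char-p} or
\ref{prop:char-0}, and let $\bx$ be as in Definition~\ref{defn:model}. In
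positive characteristic, $R$ is normal by Serre's criterion, so it is a domain.

Theorem~\ref{thm:bound} gives (2), and it gives (1) for $r\ge2$. For $r\le1$,
assertion (1) follows from $e(M)\ge\mu(M)$.
\end{proof}

\begin{remark}
Question~\ref{ques:main} fails for non-Gorenstein rings too. If $R$ is the model
above, then the trivial extension $R\ltimes R^2$ is a CM $(b,L)$-model of type
$2$. So it also satisfies Theorem~\ref{thm:main}.(1).
\end{remark}

\section{Applications to the existence of test modules}\label{sec:appl}

Recall that a CM module $M$ of dimension $r$ has \emph{minimal multiplicity} if
$e(M)=\mu(\fm M)+(1-r)\mu(M)$; see \cite{Pu}. Together with
Theorem~\ref{thm:main}.(1), the next corollary shows that over our rings, the
test modules of \cite[Thms.~A and B]{DGS} all have dimension at most two.

\begin{corollary}\label{cor:min-mult}
Let $R$ be as in Theorem~\ref{thm:main}, and let $M$ be a nonzero CM $R$-module
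of dimension $r$. Then $e(M)\ge(r!-\varepsilon)\type(M)$. If $r\ge3$, then $M$
does not have minimal multiplicity.
\end{corollary}

\begin{proof}
The module $M^\dagger=\Ext_R^{d-r}(M,R)$ is CM of dimension $r$, with
$e(M^\dagger)=e(M)$ and $\mu(M^\dagger)=\type(M)$; see \cite[Rmk.~2.5]{DGS}. The
inequality is Theorem~\ref{thm:main}.(1) for $M^\dagger$.

Suppose that $M$ has minimal multiplicity. By \cite[Lem.~2.2]{DGS}, there is a
maximal $M$-regular sequence $\mathbf y$ such that $V=M/\mathbf yM$ satisfies
$\fm^2V=0$ and $\lambda(V)=e(M)$. Then $\fm V$ lies in the socle of $V$. Hence
\[
 e(M)\le\mu(M)+\type(M)\le2e(M)/(r!-\varepsilon),
\]
which forces $r\le2$.
\end{proof}

Following \cite{Ma}, a sequence $(M_n)$ of $R$-modules of dimension $\dim(R)$ is
\emph{weakly lim CM} if $\chi_1(\mathbf y;M_n)/\mu(M_n)\to0$ for every system of
parameters $\mathbf y$ of $R$. It is \emph{weakly lim Ulrich} if in addition
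$e(M_n)/\mu(M_n)\to1$. Yhee \cite{Yh} showed that weakly lim Ulrich sequences
need not exist over non-CM domains.

\begin{corollary}\label{cor:lim}
Let $R$ be as in Theorem~\ref{thm:main}. Every weakly lim CM sequence $(M_n)$ of
$R$-modules satisfies $\liminf_ne(M_n)/\mu(M_n)\ge d!-\varepsilon$. In
particular, $R$ has no weakly lim Ulrich sequence.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:main}.(2) to $M_n$, divide by $\mu(M_n)$, and let
$n\to\infty$.
\end{proof}

We turn to sharpness. The next statement is a reformulation of Hanes's strict
lower bound for the Hilbert-Kunz multiplicity \cite{Han}. We include the short
argument.

\begin{proposition}\label{prop:Hanes}
Let $R$ be an $F$-finite CM local ring of characteristic $p>0$, and let
$2\le r\le\dim(R)$. There is a CM $R$-module $M$ of dimension $r$ such that
$e(M)<r!\,\mu(M)$.
\end{proposition}

\begin{proof}
Factoring out a regular sequence, we may assume that $r=\dim(R)$. For $q=p^n$,
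let $M_q$ be $R$ viewed as a module through the $n$th iterate of the Frobenius
map. It is MCM, and
\[
 \mu(M_q)=[k:k^q]\,\lambda(R/\fm^{[q]}),\qquad e(M_q)=[k:k^q]\,q^re(R),
\]
where $\fm^{[q]}$ is the Frobenius power of $\fm$. For $i\ge1$, the module
$(\fm^{[q]}+\fm^{q+i})/\fm^{q+i}$ is a quotient of $(R/\fm^i)^{\mu(\fm)}$. Hence
\[
 \lambda(R/\fm^{[q]})\ge\lambda(R/\fm^{q+i})-\mu(\fm)\,\lambda(R/\fm^i).
\]
Taking $i=\lceil\eta q\rceil$ for a fixed $\eta>0$, we obtain
\[
 \liminf_{q\to\infty}\frac{\mu(M_q)}{e(M_q)}\ge
 \frac{(1+\eta)^r-\mu(\fm)\eta^r}{r!}.
\]
Since $r\ge2$, the right side exceeds $1/r!$ for small $\eta$.
\end{proof}

\begin{theorem}\label{thm:dichotomy}
Fix a prime $p$ and an integer $d\ge0$. The following statements are equivalent.
\begin{enumerate}[\rm (1)]
\item Every $F$-finite CM local ring of characteristic $p$ and dimension $d$ has
an MCM module $M$ with $e(M)<2\mu(M)$.
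\item The same holds for those rings in {\rm (1)} that are normal complete
intersections.
\item $d\le2$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) $\Longrightarrow$ (2): This is a special case.

(2) $\Longrightarrow$ (3): Suppose that $d\ge3$. Theorem~\ref{thm:main}, with
$k=\overline{\mathbb F}_p$, gives an $F$-finite normal complete intersection over
which $e(M)>5\mu(M)$ for every nonzero MCM module $M$.

(3) $\Longrightarrow$ (1): Take $M=k$ if $d=0$, and $M=\fm^n$ with $n\gg0$ if
$d=1$. In both cases $e(M)=\mu(M)$. For $d=2$, use
Proposition~\ref{prop:Hanes}.
\end{proof}

In characteristic zero, Theorem~\ref{thm:main} answers
Question~\ref{ques:main} for all $d\ge3$. However, we do not know whether its
constants are optimal there, and the case $d=2$ is not decided by our methods.

\begin{question}
Let $R$ be a complete CM local ring of dimension $d\ge2$ containing $\mathbb Q$.
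Does $R$ have an MCM module $M$ with $e(M)<d!\,\mu(M)$?
\end{question}

\begin{thebibliography}{99}

\bibitem{An} C.~Anghel, \emph{The recent counterexamples to the
Eisenbud-Schreyer-Weyman Ulrich problem (2003) and to Hochster's small
Cohen-Macaulay conjecture (1973): a survey, with a generalization to arbitrary
dimension}, arXiv:2610.30027.

\bibitem{BDS} V.~Barucci, M.~D'Anna and F.~Strazzanti, \emph{A family of
quotients of the Rees algebra}, Comm. Algebra \textbf{43} (2015), 130--142.

\bibitem{BE} D.~Bayer and D.~Eisenbud, \emph{Ribbons and their canonical
embeddings}, Trans. Amer. Math. Soc. \textbf{347} (1995), 719--756.

\bibitem{BH} W.~Bruns and J.~Herzog, \emph{Cohen-Macaulay rings}, revised
edition, Cambridge University Press, 1998.

\bibitem{DGS} S.~Dey, D.~Ghosh and A.~Saha, \emph{Test properties of some
Cohen-Macaulay modules and criteria for local rings via finite vanishing of Ext
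or Tor}, arXiv preprint, December 2024.

\bibitem{Han} D.~Hanes, \emph{Notes on the Hilbert-Kunz function}, J. Algebra
\textbf{265} (2003), 619--630.

\bibitem{HH} D.~Hanes and C.~Huneke, \emph{Some criteria for the Gorenstein
property}, J. Pure Appl. Algebra \textbf{201} (2005), 4--16.

\bibitem{Har} R.~Hartshorne, \emph{Complete intersections in characteristic
$p>0$}, Amer. J. Math. \textbf{101} (1979), 380--383.

\bibitem{HUB} J.~Herzog, B.~Ulrich and J.~Backelin, \emph{Linear maximal
Cohen-Macaulay modules over strict complete intersections}, J. Pure Appl.
Algebra \textbf{71} (1991), 187--202.

\bibitem{IMW} S.~B.~Iyengar, L.~Ma and M.~E.~Walker, \emph{Non-existence of
Ulrich modules over Cohen-Macaulay local rings}, arXiv preprint, 2024.

\bibitem{JL} D.~A.~Jorgensen and G.~J.~Leuschke, \emph{On the growth of the Betti
sequence of the canonical module}, Math. Z. \textbf{256} (2007), 647--659.

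\bibitem{Le} C.~Lech, \emph{Inequalities related to certain couples of local
rings}, Acta Math. \textbf{112} (1964), 69--89.

\bibitem{LM} J.~Lyle and J.~Monta\~no, \emph{Extremal growth of Betti numbers and
trivial vanishing of (co)homology}, Trans. Amer. Math. Soc. \textbf{373} (2020),
7937--7958.

\bibitem{Ma} L.~Ma, \emph{Lim Ulrich sequences and Lech's conjecture}, Invent.
Math. \textbf{231} (2023), 407--429.

\bibitem{OA} OpenAI, \emph{A complete local domain without a small
Cohen-Macaulay module}, preprint, September 2026.

\bibitem{Pu} T.~J.~Puthenpurakal, \emph{Hilbert-coefficients of a Cohen-Macaulay
module}, J. Algebra \textbf{264} (2003), 82--97.

\bibitem{SH} I.~Swanson and C.~Huneke, \emph{Integral closure of ideals, rings,
and modules}, Cambridge University Press, 2006.

\bibitem{Ul} B.~Ulrich, \emph{Gorenstein rings and modules with high numbers of
generators}, Math. Z. \textbf{188} (1984), 23--32.

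\bibitem{Yh} F.~C.~Yhee, \emph{Ulrich modules and weakly lim Ulrich sequences do
not always exist}, arXiv:2104.05766.

\end{thebibliography}

\end{document}
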